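\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{question}{Question}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cR}{\mathcal R}
\newcommand{\hg}{\hat g}
\newcommand{\hn}{\hat\nu}
\newcommand{\hD}{\hat\nabla}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Einstein fill-ins and the Weyl problem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By the solution of the Weyl problem, every metric on the $2$-sphere with curvature greater than $\kappa$ is induced on the boundary of a convex body in the space form of curvature $\kappa$. We show that the higher dimensional version, in which the convex body is replaced by an Einstein manifold with convex boundary, is false on the $n$-sphere for every $n\ge3$ and every $\kappa$, even if the Einstein manifold may have any topology. The proof rests on a global uniqueness theorem for the Dirichlet problem for Einstein metrics. For $n\ge 6$, we also find positively curved spheres that bound no Einstein ball with mean convex boundary and the given Einstein constant.
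\end{abstract}

\maketitle

\section{Introduction}

The Dirichlet problem for the Einstein equations asks for a compact Einstein manifold with a prescribed boundary metric. It is a basic problem in Euclidean quantum gravity \cite{York, Witten}, and when the boundary is a surface it is a form of the isometric embedding problem.

All manifolds and metrics below are smooth. We write $\nu$ for the outward unit normal of a boundary, $A=\nabla\nu$ for its second fundamental form, $\mathring A$ for the trace-free part of $A$, and $H=\tr A$.

\begin{definition}
Let $(\Sigma,\gamma)$ be a closed connected Riemannian $n$-manifold and let $\kappa\in\R$. A \emph{$\kappa$-fill-in} of $(\Sigma,\gamma)$ is a compact connected Riemannian $(n+1)$-manifold $(X,g)$ with
$$ \Ric(g)=n\kappa\, g,\qquad \p X=\Sigma,\qquad g|_{T\Sigma}=\gamma .$$
It is \emph{convex} if $A\ge0$ and \emph{mean convex} if $H\ge 0$.
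\end{definition}

Einstein $3$-manifolds have constant curvature, so the solution of the Weyl problem can be stated as follows.

\begin{thm}[Nirenberg \cite{Nirenberg}, Pogorelov \cite{Pogorelov}]\label{thm-Weyl}
Every metric on $S^2$ with Gaussian curvature greater than $\kappa$ has a convex $\kappa$-fill-in diffeomorphic to a ball.
\end{thm}

For $n\ge3$, a generic metric is not that of a hypersurface in a space form, even locally (cf.\ \cite{LiWeinstein}). Schlenker \cite{Schlenker} proposed Einstein manifolds with convex boundary as the setting in which the theory of convex surfaces should continue to higher dimensions. The Weyl problem then becomes:

\begin{question}
Let $n\ge3$. Does every metric on $S^n$ with sectional curvature greater than $\kappa$ have a convex $\kappa$-fill-in?
\end{question}

The earlier results known to us are perturbative or assume symmetry. Schlenker \cite{Schlenker} proved that if an Einstein manifold has pinched negative curvature and convex umbilic boundary, then every nearby boundary metric is realized by an Einstein metric. Rivin and Schlenker \cite{RivinSchlenker} proved a rigidity theorem for deformations of Ricci-flat manifolds with umbilic boundary. The local structure of the space of Einstein metrics on a manifold with boundary was studied by Anderson \cite{Anderson} and by An and Huang \cite{AnHuang}. Explicit solutions with homogeneous boundary can be found in \cite{York, AkbarGibbons}.

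Our main result answers the Question in all dimensions.

\begin{thm}\label{thm-main}
For every $n\ge3$ and every $\kappa\in\R$, there is a metric on $S^n$ with sectional curvature greater than $\max\{\kappa,0\}$ which has no convex $\kappa$-fill-in, of any topology.
\end{thm}

The metrics in Theorem \ref{thm-main} do have a mean convex fill-in, which fails to be convex near one point. The difficulty is to exclude every other fill-in, with no a priori control on its topology or curvature. Uniqueness is false for general boundary metrics: some products $S^1\times S^2$ bound both a flat domain and two Schwarzschild domains \cite{York}. We prove that it holds near the following class of Euclidean domains.

\begin{definition}
A compact convex body $\Omega\subset\R^{n+1}$ with smooth boundary is \emph{pinched} if, for some choice of the origin,
\begin{equation}\label{eq-pinched}
2\,p_0R_0>(n-1)\Big(H_0+\sqrt{\tfrac{n}{n-1}}\,|\mathring A_0|\Big)\quad\text{on }\p\Omega .
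\end{equation}
Here $p_0=\la x,\nu\ra$ is the support function, and $R_0$, $H_0$, $A_0$ are the scalar curvature, mean curvature and second fundamental form of $\p\Omega$.
\end{definition}

This condition is open in the $C^2$-topology. For a round ball, the left side of \eqref{eq-pinched} is twice the right side.

\begin{thm}\label{thm-unique}
Let $\Omega\subset\R^{n+1}$ be a pinched convex body with boundary $\Sigma$. The Euclidean metric on $\Omega$ has a $C^\infty$-neighborhood $\mathcal U$ with the following property. If $\hg\in\mathcal U$ satisfies $\Ric(\hg)=n\kappa\,\hg$, then every mean convex $\kappa$-fill-in of $(\Sigma,\hg|_{T\Sigma})$ is isometric to $(\Omega,\hg)$, by an isometry which is the identity on $\Sigma$.
\end{thm}

\begin{remark}
When $\hg$ is flat, the Minkowski formula shows that the total mean curvature of a mean convex Ricci-flat fill-in is at least that of $\Omega$, and uniqueness can be deduced from the theorem of Shi and Tam \cite{ShiTam}. That argument needs an isometric embedding of the boundary in $\R^{n+1}$, which the metrics in Theorem \ref{thm-main} do not have. For conformally compact Einstein $4$-manifolds, a global uniqueness theorem near the round conformal infinity was proved by Chang, Ge and Qing \cite{CGQ} by a compactness argument.
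\end{remark}

Theorem \ref{thm-unique} is proved in Section \ref{sec-analysis}. We map an arbitrary fill-in to $\Omega$ by extending the coordinate functions harmonically. In combination with Reilly's formula \cite{Reilly}, this device was used for flat targets by Ros \cite{Ros}, Hang and Wang \cite{HangWang}, and Miao and Wang \cite{MiaoWang}. Our treatment of the boundary terms is modeled on Herglotz's proof \cite{Herglotz} of the rigidity of ovaloids. A curved target produces errors which are linear in the difference of the two metrics. The new ingredient is a weight, obtained from the linearized Einstein equations, for which all of these errors cancel. In Section \ref{sec-apps} we apply Theorem \ref{thm-unique} to a domain in a Schwarzschild metric of negative mass and obtain Theorem \ref{thm-main}.

In view of these examples, one might hope to save Theorem \ref{thm-Weyl} by asking only for a mean convex ball. In Section \ref{sec-top} we show that this also fails, for a topological reason, when $n\ge6$.

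\begin{thm}\label{thm-ball}
For every $n\ge6$ and every $\kappa\in\R$, there is a metric on $S^n$ with sectional curvature greater than $\max\{\kappa,0\}$ which has no contractible mean convex $\kappa$-fill-in.
\end{thm}

The closest earlier results are those of Gursky, Han and Stolz \cite{GurskyHan, GHS}, who found conformal classes on $S^{4k-1}$, $k\ge2$, which bound no conformally compact Einstein metric on the ball. Their obstruction is an index, and it vanishes on the component of the round metric in the space of metrics of positive scalar curvature. The metrics in Theorem \ref{thm-ball} are joined to the round metric through metrics of positive sectional curvature. We do not know whether Theorem \ref{thm-ball} holds for $n=3,4,5$.

\section{Analysis of harmonic extensions}\label{sec-analysis}

Throughout this section, $(X,g)$ is a mean convex $\kappa$-fill-in of $(\Sigma^n,\gamma)$, and the scalar curvature $R_\gamma$ is assumed to satisfy
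\begin{equation}\label{eq-Q}
Q:=R_\gamma-n(n-1)\kappa>2n^2|\kappa| .
\end{equation}
For symmetric $2$-tensors on $\Sigma$, put
$$[B_1,B_2]=(\tr B_1)(\tr B_2)-\la B_1,B_2\ra .$$
The contracted Gauss and Codazzi equations read
\begin{equation}\label{eq-GC}
[A,A]=Q,\qquad \dv_\gamma(A-H\gamma)=0 .
\end{equation}
In particular,
\begin{equation}\label{eq-AH}
H\ge\sqrt Q,\qquad |A|<H .
\end{equation}
No upper bound for $H$ is available, and none will be used. We begin with two estimates which depend on $X$ only through \eqref{eq-AH} and the Ricci curvature.

\begin{lemma}\label{lem-depth}\ 
\begin{enumerate}
\item[(i)] If $y\in\Sigma$ is a nearest boundary point to $x\in X$, then $d(x,y)\le 2n/H(y)$.
\item[(ii)] Let $L=2n/\min_\Sigma H$. Every Lipschitz function $f$ on $X$ satisfies
$$\int_X f^2\le 2L\int_\Sigma f^2+2L^2\int_X|\nabla f|^2 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Follow the inward normal geodesic from $y$ up to its cut point. Let $H(s)$ be the mean curvature of the parallel hypersurface at distance $s$, and let $J(s)$ be the Jacobian of the normal exponential map, so that $J(0)=1$ and $J'=-HJ$. The Riccati equation gives $H'\ge H^2/n-n|\kappa|$. Since $H(0)^2>2n^2|\kappa|$, it follows that $H$ increases and $H'\ge H^2/(2n)$. Hence the cut distance is at most $2n/H(y)$, which proves (i).

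Moreover $J$ decreases, so along the geodesic
$$f(s)^2J(s)\le 2f(0)^2+2L\int_0^s f'(\sigma)^2J(\sigma)\,d\sigma .$$
Integrating in $s$ and $y$ gives (ii).
\end{proof}

\begin{lemma}\label{lem-gradient}
If $v$ is a harmonic function on $X$ with smooth boundary value $f$, then
$$\sup_X|\nabla v|\le C(n)\,\sup_\Sigma\Big(|\nabla f|+\sqrt{|\kappa|}\,|f|+\frac{|\nabla^2f|+|\kappa||f|}{H}\Big),$$
where the derivatives of $f$ are taken on $(\Sigma,\gamma)$.
\end{lemma}

\begin{proof}
By the Bochner formula, $P=|\nabla v|^2+n|\kappa|v^2$ is subharmonic, so it attains its maximum at a point of $\Sigma$. Let $z=\p_\nu v$. At that point,
\begin{equation}\label{eq-tang}
z\nabla z+\nabla^2f(\nabla f)+n|\kappa|f\,\nabla f=0
\end{equation}
and
\begin{equation}\label{eq-normal}
0\le\tfrac12\p_\nu P=\la\nabla z,\nabla f\ra-A(\nabla f,\nabla f)-z\Delta_\gamma f-Hz^2+n|\kappa|fz .
\end{equation}
It suffices to estimate $|z|$ there, and we may assume $|z|>2|\nabla f|$. Put $m=|\nabla^2f|+n|\kappa||f|$. Then $|\la\nabla z,\nabla f\ra|\le m|z|/4$ by \eqref{eq-tang}, and $|A(\nabla f,\nabla f)|\le Hz^2/4$ by \eqref{eq-AH}. So \eqref{eq-normal} gives $\frac34H|z|\le(\sqrt n+\frac14)\,m$.
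\end{proof}

The form $[\cdot,\cdot]$ has Lorentzian signature. The next lemma is a quantitative version of its reverse Cauchy--Schwarz inequality.

\begin{lemma}\label{lem-algebra}
Let $A$ and $\hat A$ be symmetric $n\times n$ matrices with positive traces $H$ and $\hat H$, such that $[A,A]=[\hat A,\hat A]=Q>0$. Then
$$\frac{(H-\hat H)^2}{H}\le\frac{\hat M}{Q}\,[\hat A,A-\hat A],\qquad\text{where }\ \hat M=\hat H+\sqrt{\tfrac n{n-1}}\,|\mathring{\hat A}| .$$
\end{lemma}

\begin{proof}
Let $c=\sqrt{nQ/(n-1)}$. Since $[A,A]=\frac{n-1}nH^2-|\mathring A|^2$, we can write $H=c\cosh s$ and $|\mathring A|=\sqrt Q\sinh s$ with $s\ge0$. Define $\hat s$ in the same way, so that $\hat M=ce^{\hat s}$. The Cauchy--Schwarz inequality for the trace-free parts gives
$$[\hat A,A-\hat A]\ge Q\,\big(\cosh(s-\hat s)-1\big).$$
On the other hand,
$$\frac{(H-\hat H)^2}{H}=c\,\frac{\cosh(s+\hat s)-1}{\cosh s}\,\big(\cosh(s-\hat s)-1\big),$$
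and $\cosh(s+\hat s)\le e^{\hat s}\cosh s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-unique}]
Let $\gamma=\hg|_{T\Sigma}$ and let $(X,g)$ be a mean convex $\kappa$-fill-in of $(\Sigma,\gamma)$. Quantities which belong to $(\Omega,\hg)$ carry a hat. The letter $C$ and the constants in $O(\cdot)$ depend only on $\Omega$. The letter $\e$ denotes a number, independent of $X$, which can be made arbitrarily small by shrinking $\mathcal U$.

By convexity and \eqref{eq-pinched}, the functions $R_0$, $H_0$ and $p_0$ are positive. Since $|\kappa|\le\e$, we may assume that \eqref{eq-Q} holds, that $Q\ge 1/C$, and that $\hat H>0$.

\medskip
\noindent\emph{Step 1: coordinates and weight on $\Omega$.}
The $\hg$-harmonic extensions of the coordinate functions of $\Sigma$ define a map which is $C^\infty$-close to the identity and fixes $\Sigma$. It is therefore a diffeomorphism of $\Omega$. After pushing $\hg$ forward by this map, we may assume that the standard coordinates are $\hg$-harmonic:
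\begin{equation}\label{eq-harm}
\hg^{\alpha\beta}\,\hat\Gamma^\lambda_{\alpha\beta}=0 .
\end{equation}

As $\kappa$ is small, there is a unique solution $\rho$ of
$$\hat\Delta\rho+2n\kappa\rho=n+1\ \text{ in }\Omega,\qquad \rho=\tfrac12|x|^2\ \text{ on }\Sigma ,$$
and $\rho$ is $C^\infty$-close to $\frac12|x|^2$. Define
$$\Phi=\tfrac12(\hat\Delta\rho)\,\hg-\hD^2\rho,\qquad \hat p=\p_{\hn}\rho .$$
Then $\Phi$ is $C^\infty$-close to $\frac{n-1}2$ times the Euclidean metric, and $\hat p$ is close to $p_0$. In particular $|\hD\Phi|+|\hD^2\Phi|\le\e$. By \eqref{eq-pinched}, there is $\theta\in(0,1)$, depending only on $\Omega$, such that for small $\mathcal U$
\begin{equation}\label{eq-theta}
\Phi(\hn,\hn)\,\hat M\le\theta\,\hat p\,Q\quad\text{on }\Sigma .
\end{equation}

We use $\hg$ to identify symmetric tensors with endomorphisms. Let $\cR$ be the self-adjoint operator on symmetric tensors given by $\cR(P)v=P^{\alpha\beta}\hat R(v,\p_\alpha)\p_\beta$, with the sign for which $\cR(\hg)=\Ric(\hg)$. Its norm is at most $\e$. We claim that
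\begin{equation}\label{eq-Phi}
\widehat{\dv}\,\Phi=0,\qquad \hat\Delta\Phi+2\cR(\Phi)=0 .
\end{equation}
The first equation holds because $\widehat{\dv}\,\Phi=-\frac12d(\hat\Delta\rho+2n\kappa\rho)$. For the second, recall that on an Einstein manifold the Lichnerowicz Laplacian $\hat\Delta+2\cR-2n\kappa$ commutes with the Hessian. Hence
$$(\hat\Delta+2\cR)\hD^2\rho=\hD^2(\hat\Delta\rho+2n\kappa\rho)=0 .$$
Also $(\hat\Delta+2\cR)\big((\hat\Delta\rho)\hg\big)=\hat\Delta(\hat\Delta\rho+2n\kappa\rho)\,\hg=0$. This proves \eqref{eq-Phi}.

\medskip
\noindent\emph{Step 2: the comparison map.}
Let $u:X\to\R^{n+1}$ have $g$-harmonic components and restrict to the identity on $\Sigma$. By the maximum principle and convexity, $u(X)\subset\Omega$. We regard $u$ as a map $(X,g)\to(\Omega,\hg)$. Lemma \ref{lem-gradient} and \eqref{eq-AH} give
\begin{equation}\label{eq-Lip}
|du|\le C .
\end{equation}
Let $\{e_i\}$ be a local orthonormal frame on $X$; repeated indices are summed. Put
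$$u_i=du(e_i),\quad S=\nabla du,\quad \tau=S_{ii},\quad G=u_i\otimes u_i,\quad D=G-\hg^{-1}.$$
Here $D$ is a section of the symmetric square of $u^*T\Omega$, and it vanishes exactly where $du$ is an isometry. We also view $\Phi$ as a tensor on $u^*T\Omega$. Since the components of $u$ are harmonic, $\tau^\lambda=\hat\Gamma^\lambda_{\alpha\beta}G^{\alpha\beta}$. So \eqref{eq-harm} implies
\begin{equation}\label{eq-tau}
|\tau|\le\e|D| .
\end{equation}

\medskip
\noindent\emph{Step 3: the interior identity.}
The metrics $g$ and $\hg$ have the same Einstein constant. The Ricci identity therefore gives
$$\nabla_iS_{ij}=\nabla_j\tau+n\kappa\,u_j-\cR(G)u_j=\nabla_j\tau-\cR(D)u_j .$$
Since $\Phi(\cR(D)u_j,u_j)=\la\Phi,\cR(D)\ra+O(\e|D|^2)$, we obtain
\begin{equation}\label{eq-LD}
\tfrac12\la\Phi,\Delta D\ra=\Phi(S_{ij},S_{ij})+\Phi(\nabla_j\tau,u_j)-\la\Phi,\cR(D)\ra+O(\e|D|^2).
\end{equation}
By the chain rule, \eqref{eq-Phi} and \eqref{eq-tau}, the Laplacian of $\Phi$ on $X$ is
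\begin{equation}\label{eq-LPhi}
\Delta\Phi=G^{\alpha\beta}\hD_\alpha\hD_\beta\Phi+\hD_\tau\Phi=-2\cR(\Phi)+O(\e|D|).
\end{equation}
Next,
\begin{equation}\label{eq-div}
\begin{split}
\Phi(\nabla_j\tau,u_j)&=\dv\big(\Phi(\tau,du)\big)-\Phi(\tau,\tau)-G^{\alpha\beta}(\hD_\alpha\Phi)(\tau,\p_\beta)\\
&=\dv\big(\Phi(\tau,du)\big)+O(\e|D|^2),
\end{split}
\end{equation}
because $\widehat{\dv}\,\Phi=0$ allows us to replace $G$ by $D$ in the last term of the first line. Now apply Green's formula to $\frac12\la\Phi,\Delta D\ra-\frac12\la\Delta\Phi,D\ra$. The curvature terms in \eqref{eq-LD} and \eqref{eq-LPhi} cancel, since $\cR$ is self-adjoint. Writing $u_\nu=du(\nu)$ and using \eqref{eq-div}, we find
\begin{equation}\label{eq-Green}
\int_X\Phi(S_{ij},S_{ij})=\int_\Sigma\mathcal B+O\Big(\e\int_X|D|^2\Big),
\end{equation}
where
$$\mathcal B=\Phi\big(S(\nu,e_i),u_i\big)-\Phi(\tau,u_\nu)-\tfrac12\la\hD_{u_\nu}\Phi,D\ra .$$

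\medskip
\noindent\emph{Step 4: the boundary terms.}
Along $\Sigma$, let $\{e_a\}_{a=1}^n$ be an orthonormal tangent frame, so that $du(e_a)=e_a$. Put
$$w=u_\nu-\hn,\qquad B=A-\hat A,\qquad b=H-\hat H .$$
Then $|w|\le C$ by \eqref{eq-Lip}, and
\begin{equation}\label{eq-Dw}
D=\hn\otimes w+w\otimes\hn+w\otimes w .
\end{equation}
From the definition of $S$,
$$S(e_a,\nu)=\hD_aw-Be_a,\qquad S(\nu,\nu)-\tau=-S(e_a,e_a)=\hat H\hn-Hu_\nu .$$
Substituting these three formulas gives
\begin{align*}
\mathcal B={}&\Phi(\hD_aw,e_a)-\hat H\,\Phi(\hn,w)-(\hD_{\hn}\Phi)(\hn,w)\\
&-\Phi(Be_a,e_a)-b\,\Phi(\hn,\hn)\\
&-2b\,\Phi(\hn,w)-H\,\Phi(w,w)+O(\e|w|^2).
\end{align*}

The first line has integral zero. Indeed, the vector field $Y=\Phi w$ along $\Sigma$ satisfies $\int_\Sigma\la\hD_aY,e_a\ra=\int_\Sigma\hat H\la Y,\hn\ra$, and $(\hD_a\Phi)(e_a,w)=-(\hD_{\hn}\Phi)(\hn,w)$ by \eqref{eq-Phi}.

By the definition of $\Phi$, the second line equals
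$$-\big[\hD^2\rho|_{T\Sigma},B\big]=-[\nabla^2_\gamma\rho,B]-\hat p\,[\hat A,B].$$
Both $A$ and $\hat A$ satisfy \eqref{eq-GC}, so $b\gamma-B$ is divergence free and $\int_\Sigma[\nabla^2_\gamma\rho,B]=0$. Thus \eqref{eq-Green} yields
\begin{multline}\label{eq-key}
\int_X\Phi(S_{ij},S_{ij})+\int_\Sigma\Big(\hat p\,[\hat A,B]+2b\,\Phi(\hn,w)+H\,\Phi(w,w)\Big)\\
\le C\e\Big(\int_X|D|^2+\int_\Sigma|w|^2\Big).
\end{multline}

\medskip
\noindent\emph{Step 5: conclusion.}
As $\Phi$ is positive definite, Lemma \ref{lem-algebra} and \eqref{eq-theta} give
$$|2b\,\Phi(\hn,w)|\le\frac{b^2\,\Phi(\hn,\hn)}{\theta H}+\theta H\,\Phi(w,w)\le\hat p\,[\hat A,B]+\theta H\,\Phi(w,w).$$
Since $H\ge1/C$, the left side of \eqref{eq-key} is at least $E/C$, where
$$E=\int_X|S|^2+\int_\Sigma|w|^2 .$$
On the other hand, $|\nabla D|\le C|S|$ by \eqref{eq-Lip}, and $|D|\le C|w|$ on $\Sigma$ by \eqref{eq-Dw}. Lemma \ref{lem-depth}(ii), applied to $|D|$, gives $\int_X|D|^2\le CE$. Hence $E\le C\e E$. For small $\e$ this forces $E=0$, and so $D=0$.

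Thus $u$ is a local isometry. It sends interior points to interior points, so it is a covering map from $X$ to $\Omega$. It has one sheet, because it is the identity on the boundary.
\end{proof}

\section{Application to the Weyl problem}\label{sec-apps}

Let $n\ge3$. We first show that a pinched body can be on the verge of losing its convexity.

\begin{lemma}\label{lem-body}
There are a pinched convex body $\Omega\subset\R^{n+1}$ and a point $q\in\p\Omega$ such that $A_0>0$ on $\p\Omega\setminus\{q\}$, while the principal curvatures at $q$ are $0,\mu_q,\dots,\mu_q$ with $\mu_q>0$.
\end{lemma}

\begin{proof}
Suppose a hypersurface has principal curvatures $\lambda,\mu,\dots,\mu$ with $\lambda\ge0$ and $\mu>0$. Put $\omega=2\lambda+(n-2)\mu$. Then
$$R_0=(n-1)\mu\omega,\qquad H_0+\sqrt{\tfrac n{n-1}}\,|\mathring A_0|=H_0+|\lambda-\mu|=\max\{n\mu,\omega\}.$$
So \eqref{eq-pinched} is equivalent to
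\begin{equation}\label{eq-two}
2p_0\,\omega>n\quad\text{and}\quad 2p_0\,\mu>1 .
\end{equation}

Consider the odd piecewise linear function whose graph over $[0,\infty)$ joins the points $(0,0)$, $(1,4)$, $(2,3)$, $(8,0)$ and then follows the axis. Smoothing it slightly, we obtain a smooth odd function $\chi$ supported in $(-9,9)$ with the following properties for $\sigma>0$:
\begin{itemize}
\item $\chi(\sigma)\ge0$ and $\chi'(\sigma)\ge-1$, with $\chi'(3/2)=-1$;
\item $\chi'(\sigma)\ge-1/2$ wherever $\chi(\sigma)<\sigma$.
\end{itemize}
For small $\delta>0$, let $\psi(r)=r+\delta\chi(r/\delta)$. Replace the cap of the unit upper hemisphere over $\{r\le9\delta\}$ by the graph of the radial function $h$ with
$$h'=-\frac{\psi}{\sqrt{1-\psi^2}},\qquad h=\sqrt{1-r^2}\ \text{ near }r=9\delta .$$
With $\sigma=r/\delta$, the principal curvatures of this graph are
$$\lambda=\psi'=1+\chi'(\sigma)\ge0,\qquad \mu=\frac\psi r=1+\frac{\chi(\sigma)}\sigma\ge1 .$$
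The new hypersurface is smooth and bounds a convex body $\Omega'$. The properties of $\chi$ give
$$\omega=n+2\chi'(\sigma)+(n-2)\frac{\chi(\sigma)}{\sigma}\ge n-1\ge\tfrac23n .$$
Also $p_0=h\sqrt{1-\psi^2}+r\psi$ tends to $1$ uniformly as $\delta\to0$. Once $p_0>3/4$, \eqref{eq-two} holds and $\Omega'$ is pinched.

Let $q$ be a point of the graph with $r=3\delta/2$, where $\lambda=0$. The signed distance function $d$ of $\p\Omega'$ is convex, and it is smooth near $\p\Omega'$. For small $\eta>0$, put
\begin{equation}\label{eq-phi}
\phi=d+\eta|x-q|^4,\qquad \Omega=\{\phi\le0\}.
\end{equation}
Then $\Omega$ is convex and pinched. The Hessian of $\phi$ is positive definite along $\p\Omega\setminus\{q\}$, and $\phi$ has the same $2$-jet as $d$ at $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By scaling, it is enough to treat all sufficiently small $|\kappa|$. Take $\Omega$ and $q$ from Lemma \ref{lem-body}, and $\phi$ from \eqref{eq-phi}. Choose Euclidean coordinates $(x_0,y)\in\R\times\R^n$, with $r=|y|$, such that at the point $q$
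$$x_0=0,\qquad r=r_0>\operatorname{diam}\Omega,\qquad \nu=\p_r,\qquad A_0(\p_{x_0},\cdot)=0 .$$
Then $r>0$ on $\Omega$. For small $t$ and $\kappa$, the Riemannian Schwarzschild--Kottler metric
$$g_{t,\kappa}=V\,dx_0^2+V^{-1}dr^2+r^2g_{S^{n-1}},\qquad V=1+t\,r^{2-n}-\kappa r^2,$$
is defined on a neighborhood of $\Omega$ and satisfies $\Ric=n\kappa\,g_{t,\kappa}$. It is Euclidean when $t=\kappa=0$. Put
$$k=\frac{n-2}{2r_0^{\,n}},\qquad c=kr_0-\frac{k}{2\mu_q},\qquad \Omega_t=\Big\{\phi+\tfrac12\,c\,t\,x_0^2\le0\Big\}.$$
The domains $\Omega_t$ depend smoothly on $t$. Their boundaries all pass through $q$, with the same tangent space there.

Let $\kappa=0$ for the moment. Denote by $A_t$ the second fundamental form of $\p\Omega_t$ in $g_{t,0}$, and by $K_t$ its intrinsic sectional curvature. At $q$ we have $d\phi=dr$ and $\Gamma^r_{00}=-\frac12VV'$, where $V'=-2kr_0t$. So the unit vector $e=V^{-1/2}\p_{x_0}$ satisfies
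\begin{equation}\label{eq-Aee}
A_t(e,e)=V^{-3/2}\Big(ct+\tfrac12VV'\Big)=-\frac{kt}{2\mu_q}+O(t^2).
\end{equation}
Hence $\p\Omega_t$ is not convex for small $t>0$.

Let $v\in T_q\p\Omega_t$ be a unit vector orthogonal to $e$. It is tangent to the factor $S^{n-1}$, so the ambient sectional curvature of $e\wedge v$ is $-V'/(2r_0)=kt$. Moreover $A_t(v,v)=\mu_q+O(t)$ and $A_t(e,v)=O(t)$. The Gauss equation and \eqref{eq-Aee} give
\begin{equation}\label{eq-K}
K_t(e\wedge v)=\tfrac12kt+O(t^2).
\end{equation}
Identify $\Omega_t$ with $\Omega$ by a smooth family of diffeomorphisms which starts at the identity and fixes $q$ and the tangent vectors at $q$. Then $K_t$ is a smooth family of functions on the compact Grassmann bundle of $2$-planes of $\p\Omega$. The function $K_0$ is nonnegative. It vanishes only on the planes at $q$ which contain $\p_{x_0}$, and there $\p_tK_t|_{t=0}=k/2>0$ by \eqref{eq-K}. By compactness, $K_t>0$ everywhere for small $t>0$.

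Fix $t>0$ so small that, in addition, $g_{t,0}$ pulls back to a metric in the interior of the set $\mathcal U$ of Theorem \ref{thm-unique}. For all small $|\kappa|$, the pull-back $\hg$ of $g_{t,\kappa}$ still lies in $\mathcal U$, its boundary is not convex, and its boundary metric $\gamma$ has sectional curvature greater than $|\kappa|$. A convex $\kappa$-fill-in of $\gamma$ would be mean convex, and hence isometric to $(\Omega,\hg)$ by Theorem \ref{thm-unique}. This is a contradiction.
\end{proof}

\begin{remark}
In graph coordinates, the metric of $\p\Omega'$ differs from the round metric by a tensor whose $j$-th derivatives are $O(\delta^{2-j})$ for $j\le2$. The later perturbations are arbitrarily small in $C^\infty$. So, up to scale, the metrics in Theorem \ref{thm-main} can be taken arbitrarily close to the round metric in $C^{1,\alpha}$, for any $\alpha<1$.
\end{remark}

\section{Mean convexity and the topology of fill-ins}\label{sec-top}

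Where the boundary has large scalar curvature, a mean convex fill-in is thin by Lemma \ref{lem-depth}. Together with Lemma \ref{lem-gradient}, this forces slowly varying maps to extend from the boundary to the interior. Below, maps to the unit sphere $S^m$ are differentiated as maps to $\R^{m+1}$.

\begin{prop}\label{prop-extend}
There is a constant $C_0=C_0(n,m)$ with the following property. Let $(\Sigma^n,\gamma)$ be closed and connected with $R_\gamma>0$. Let $F:\Sigma\to S^m$ be a smooth map which equals a point $*$ outside a compact set $U$. Suppose that for some $\Lambda>0$,
$$|dF|^2+|\nabla^2F|\le\Lambda^2\ \text{ on }\Sigma,\qquad R_\gamma\ge C_0^2\Lambda^2\ \text{ on }U .$$
If $|\kappa|$ is sufficiently small, depending on $\gamma$ and $\Lambda$, then $F$ extends to a continuous map $X\to S^m$ for every mean convex $\kappa$-fill-in $X$.
\end{prop}

\begin{proof}
For small $|\kappa|$, \eqref{eq-Q} holds and $Q\ge R_\gamma/4$. So $H\ge\frac12\sqrt{R_\gamma}$ on $\Sigma$, and $H\ge C_0\Lambda/2$ on $U$. Let $Y:X\to\R^{m+1}$ be the harmonic extension of $F$. Since $\nabla^2F$ vanishes outside $U$, Lemma \ref{lem-gradient} shows that
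$$|dY|\le C_1\Lambda,\qquad C_1=C_1(n,m)\ge1,$$
provided $C_0\ge2$ and $|\kappa|$ is small. Put $\delta=1/(2C_1\Lambda)$ and $C_0=10nC_1$. Then $2n/H<\delta$ on $U$.

On the set $X'=\{x:d(x,U)\le\delta\}$ we have $|Y|\ge1/2$. Suppose $d(x,U)=\delta$, and let $y$ be a nearest boundary point to $x$. Then $d(x,y)\le\delta$, and $y\notin U$ by Lemma \ref{lem-depth}(i). Hence $|Y(x)-*|\le1/2$.

Let $\pi:S^m\to S^m$ be a map homotopic to the identity which sends the closed hemisphere centered at $*$ to $*$. The map which equals $\pi(Y/|Y|)$ on $X'$ and $*$ elsewhere is continuous, and it extends $\pi\circ F$. As $F$ is homotopic to $\pi\circ F$, it extends too.
\end{proof}

To prove Theorem \ref{thm-ball}, we shrink the orbits of a group action by Cheeger's method \cite{Cheeger}. As in the work of Lawson and Yau \cite{LawsonYau}, this produces large scalar curvature.

\begin{proof}[Proof of Theorem \ref{thm-ball}]
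Let the group $S^3$ of unit quaternions act on the unit sphere $S^n\subset\mathbb H\oplus\operatorname{Im}\mathbb H\oplus\R^{n-6}$ by
$$a\cdot(q,v,z)=(aq,\,ava^{-1},\,z).$$
For $s>0$, let $\gamma_s$ be the quotient metric on $(S^3\times S^n)/S^3\cong S^n$, where the first factor is round of radius $s$ and the action is diagonal. Horizontal $2$-planes project injectively to the second factor. So $\gamma_s$ has positive sectional curvature by O'Neill's formula. As $s\to\infty$, it tends to the round metric.

Identify the open set $\{q\ne0\}$ with $S^3\times B^{n-3}$, where $B^{n-3}$ is the open unit ball, by
$$a=q/|q|,\qquad \xi=(a^{-1}va,\,z).$$
The group acts by left multiplication on $a$ and fixes $\xi$. Hence the round metric has the form $\check\gamma+\la P\vartheta,\vartheta\ra$ with $\vartheta=a^{-1}da+\beta$. Here $\check\gamma$ is a metric on $B^{n-3}$, $\beta$ is an $\operatorname{Im}\mathbb H$-valued $1$-form on $B^{n-3}$, and $P=P(\xi)$ is positive definite. In this notation, Cheeger's formula is
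\begin{equation}\label{eq-Cheeger}
\gamma_s=\check\gamma+s^2\big\la P(P+s^2)^{-1}\vartheta,\vartheta\big\ra .
\end{equation}

Let $U=\{|\xi|\le1/2\}$. Choose a smooth map $\varphi:B^{n-3}\to S^{n-3}$ which equals $*$ for $|\xi|\ge1/2$ and takes $\{|\xi|<1/2\}$ diffeomorphically to the complement of $*$. Define $F:S^n\to S^{n-3}$ by $F=\varphi(\xi)$ on $U$ and $F=*$ elsewhere.

For $|\xi_0|\le1/2$, substitute $\xi=\xi_0+s\zeta$ in \eqref{eq-Cheeger}. As $s\to0$, the metrics $s^{-2}\gamma_s$ on $S^3\times\{|\zeta|\le1\}$ converge smoothly, uniformly in $\xi_0$, to the product of the unit $3$-sphere with a flat metric. In these coordinates the first and second derivatives of $F$ are $O(s)$. Scaling back to $\gamma_s$, we find
$$s^2R_{\gamma_s}\to6\ \text{ uniformly on }U,\qquad |dF|^2+|\nabla^2F|=O(s^{-1}).$$
So Proposition \ref{prop-extend} applies to $\gamma_s$ and $F$ when $s$ is small. Fix such an $s$. For all small $|\kappa|$, the sectional curvature of $\gamma_s$ exceeds $|\kappa|$, and $F$ extends over every mean convex $\kappa$-fill-in of $\gamma_s$. If one of these were contractible, $F$ would be null-homotopic.

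However, $F^{-1}(\varphi(0))$ is the standard sphere $S^3=\{v=z=0\}$. Its Pontryagin framing differs from the standard framing by the double covering $S^3\to SO(3)\subset SO(n-3)$. This map represents twice a generator of $\pi_3(SO)\cong\mathbb Z$ (see \cite[\S\S 22--24]{Steenrod}). The $J$-homomorphism takes $\pi_3(SO)$ onto the stable stem $\pi_3^s\cong\mathbb Z/24$ (see \cite{Adams}). So the stable class of $F$ has order $12$, and $F$ is not null-homotopic. This proves the theorem for small $|\kappa|$, and the general case follows by scaling.
\end{proof}

On manifolds other than spheres, the same proposition excludes mean convex fill-ins of every topology.

\begin{cor}
Let $N$ be a closed connected manifold with a metric of positive scalar curvature, and suppose that $N$ is not the boundary of a compact manifold. Let $m\ge1$. For all large $L$, the product of $N$ with the round $m$-sphere of radius $L$ has no mean convex Ricci-flat fill-in.
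\end{cor}

\begin{proof}
Apply Proposition \ref{prop-extend} to the projection $F:N\times S^m\to S^m$, with $U=N\times S^m$ and $\Lambda=O(L^{-1})$. If there were such a fill-in, $F$ would extend smoothly over it. A regular fiber of the extension would be a compact manifold with boundary $N$.
\end{proof}

This applies to $\mathbb{RP}^2\times S^{n-2}$ for $n\ge3$ and to $\mathbb{CP}^2\times S^{n-4}$ for $n\ge5$, although each of these manifolds is a boundary.

\end{document}
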